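\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Two-term Weyl law on polytopes]{A two-term Weyl law for Dirichlet-to-Neumann operators on polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove a two-term Weyl law for the Dirichlet-to-Neumann operator of $-\Delta+\gamma^{-2}$ on every bounded Lipschitz polytope in $\R^d$, $d\geq3$. The second term is a sum over the edges, with a coefficient that is an explicit function of the dihedral angle. The law holds for the counting function itself, without averaging, and needs no convexity, arithmetic or dynamical hypothesis. It is uniform in $\gamma\in(0,\infty]$. It therefore covers the Steklov problem, the negative spectrum of the Robin Laplacian with a large parameter, and the limit $\gamma\to0$ that arises in non-local domain decomposition methods.
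\end{abstract}

\maketitle

\section{Introduction}

Non-overlapping domain decomposition methods pass Robin data between subdomains. In the version of the Optimized Schwarz Method due to Claeys \cite{Cl,CP}, which remains coercive at cross-points, these data are built from the Dirichlet-to-Neumann (DtN) operator $T_\gamma$ of $-\Delta+\gamma^{-2}$ on each subdomain. Beck, Canzani and Marzuola \cite{BCM} related this method to the classical one by showing that, on a planar curvilinear polygon, $T_\gamma$ is close to the identity on slowly varying functions as $\gamma\to0$. Their argument is spectral: only finitely many eigenvalues of $T_\gamma$ stay away from $[1,\infty)$, and these are created by the convex vertices. This raises the question of how the whole spectrum of $T_\gamma$ is distributed, and how the singularities of the boundary enter, on the three-dimensional polyhedra that serve as subdomains. For $\gamma=\infty$ this is a question about the Steklov problem. See \cite{CGGS,GLP} for surveys.

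In the plane much is known. The bottom of the spectrum as $\gamma\to0$ is studied in \cite{Kh,KOP,Pa}, and the high Steklov eigenvalues of curvilinear polygons in \cite{LPPS,GMW}. In higher dimensions, the leading term of the counting function is known on Lipschitz domains \cite{Ag,Ro}, but the second term has been found only in special cases. For smooth boundaries it follows from \cite{DG} when periodic geodesics have measure zero. Ivrii \cite{Iv18} obtained a sharp remainder, and under further hypotheses a second term, on manifolds that have edges but no vertices. Girouard, Lagac\'e, Polterovich and Savo \cite{GLPS} computed the second term for cuboids by separating variables. For sloshing in certain triangular prisms, Mayrand, Sen\'ecal and St-Amant \cite{MSS} conjectured a two-term formula on the basis of quasimodes. To our knowledge, cuboids are the only polytopes on which a two-term law for the Steklov counting function has been proved.

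Our main result, Theorem \ref{thm:main}, establishes such a law on all Lipschitz polytopes, uniformly in $\gamma$. It is the analogue for DtN operators of Weyl's two-term conjecture for the Laplacian \cite{Iv80,Va,SV}.

\subsection{The counting function}
Let $d\geq3$. By a \emph{Lipschitz polytope} we mean a bounded Lipschitz domain $\Omega\subset\R^d$ whose boundary is a finite simplicial complex. We call the $(d-1)$-simplices \emph{faces} and the $(d-2)$-simplices \emph{edges}, and we let $\Sigma$ be the union of the $(d-3)$-simplices. An edge $\ell$ has measure $|\ell|$ and interior dihedral angle $2\alpha_\ell\in(0,2\pi)$.

For $\gamma\in(0,\infty]$, let $\sigma_1\leq\sigma_2\leq\cdots$ be the eigenvalues of
\[
(-\Delta+\gamma^{-2})u=0\ \text{ in }\Omega,\qquad \pa_\nu u=\sigma u\ \text{ on }\pa\Omega,
\]
and set $N_\gamma(\sigma)=\#\{j:\sigma_j<\sigma\}$. For finite $\gamma$, the numbers $\gamma\sigma_j$ are the eigenvalues of $T_\gamma$ in the normalization of \cite{BCM}. Also, $N_\gamma(\sigma)$ is the number of eigenvalues below $-\gamma^{-2}$ of the Laplacian with the Robin condition $\pa_\nu u=\sigma u$.

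For $\alpha\in(0,\pi)$ and $t>0$, let $\mu=\pi/(2\alpha)$ and
\begin{align}
\vartheta_-(t)&=-\int_0^\infty\frac{\sinh((\frac\pi2-\alpha)\tau)\,\sin(2t\tau)}{2\tau\cosh(\frac{\pi\tau}2)\sinh(\alpha\tau)}\,d\tau,\label{eqn:minus}\\
\vartheta_+(t)&=\vartheta_-(t)+\frac{\pi\mu}{2}+\operatorname{Arg}\big(1+e^{-2\mu t-i\pi\mu}\big).\label{eqn:plus}
\end{align}
These are the phases of the odd and even surface waves in a planar sector of opening $2\alpha$. They are continuous in $(\alpha,t)$. Define the bounded function
\begin{equation}\label{eqn:Xi}
\Xi_\alpha(\lambda)=\begin{cases}\#\{m\geq1:(2m-1)\alpha<\arcsin\lambda\},&0<\lambda\leq1,\\[2pt]
\frac1\pi\big(\vartheta_+(t)+\vartheta_-(t)\big)-\frac12,&\lambda=\cosh t>1.\end{cases}
\end{equation}
Since $\Xi_{\pi/2}=0$, flat edges of the triangulation do not contribute below.

\begin{thm}\label{thm:main}
Let $\Omega\subset\R^d$, $d\geq3$, be a Lipschitz polytope, and let $B^{d-1}$ be the unit ball of $\R^{d-1}$. As $\sigma\to\infty$, uniformly in $\gamma\in(0,\infty]$,
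\begin{align*}
N_\gamma(\sigma)={}&\frac{|B^{d-1}|\,|\pa\Omega|}{(2\pi)^{d-1}}\,(\sigma^2-\gamma^{-2})_+^{\frac{d-1}2}\\
&+\sum_\ell\frac{|\ell|}{(2\pi)^{d-2}}\int_{\R^{d-2}}\Xi_{\alpha_\ell}\bigg(\frac{\sigma}{\sqrt{\gamma^{-2}+|\eta|^2}}\bigg)d\eta+o(\sigma^{d-2}).
\end{align*}
\end{thm}

The proof gives no rate for the remainder, and it does not treat curved faces.

\subsection{Three-dimensional polyhedra}
When $d=3$, the second term has a closed form in two limiting regimes. For $\theta\in(0,2\pi)$, set
\[
c(\theta)=\frac1\pi\int_0^\infty\Big(\frac{\tanh(\pi\tau)}{\tanh(\theta\tau)}-1\Big)d\tau .
\]

\begin{cor}\label{cor:3d}
Let $\Omega\subset\R^3$ be a Lipschitz polytope.
\begin{enumerate}
\item[1.] For fixed $\gamma\in(0,\infty]$, and in particular for the Steklov problem,
\begin{align*}
N_\gamma(\sigma)&=\frac{|\pa\Omega|}{4\pi}\,\sigma^2+\sigma\sum_\ell|\ell|\,c(2\alpha_\ell)+o(\sigma),\\
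\sigma_j&=\Big(\frac{4\pi j}{|\pa\Omega|}\Big)^{1/2}-\frac{2\pi}{|\pa\Omega|}\sum_\ell|\ell|\,c(2\alpha_\ell)+o(1).
\end{align*}
\item[2.] For fixed $0<\lambda\leq1$ and $\gamma\to0$, the number of eigenvalues of $T_\gamma$ below $\lambda$ is
\[
\frac1{\pi\gamma}\sum_\ell|\ell|\sum_{m\geq1:\,(2m-1)\alpha_\ell<\arcsin\lambda}\Big(\frac{\lambda^2}{\sin^2((2m-1)\alpha_\ell)}-1\Big)^{1/2}+o(\gamma^{-1}).
\]
\end{enumerate}
\end{cor}

The value $c(\pi/2)=1/(2\pi)$ agrees with \cite{GLPS}. As $\theta\to\pi$ we have $c(\theta)\sim(\pi-\theta)/(8\pi)$, which matches the mean curvature term for smooth boundaries \cite{PS}. Part 2 shows that the finitely many exceptional eigenvalues of \cite{BCM} become, in three dimensions, a family of size comparable to $\gamma^{-1}$.

The proof has three steps. In Section \ref{sec:model} we bracket the non-local DtN problem between two differential operators on a thin boundary layer, and we count eigenvalues in a truncated sector. The sector is solved by the method of Malyuzhinets \cite{Ma} and Peters \cite{Pe}. Its eigenvalues are those of Ursell \cite{Ur}, and we do not claim its explicit solutions as new (see also \cite{Ly,LF}). In Section \ref{sec:smooth} we compute a smoothed counting function, using scales adapted to the distance from $\Sigma$ as in Seeley \cite{Se}. In Section \ref{sec:window} we remove the smoothing. Here we follow the principle of \cite{DG,Iv80} that periodic rays must be rare, in its form for branching billiards \cite{SV}. We need no parametrix at the edges or vertices, because a conservation law for defect measures is enough to follow waves across an edge. Section \ref{sec:app} contains the proof of Corollary \ref{cor:3d}.

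\section{Estimates on the model operators}\label{sec:model}

In this section we reduce Theorem \ref{thm:main} to a boundary layer and then study its cross-section at an edge. Set
\[
L=\sigma,\qquad E=-(\gamma\sigma)^{-2}\leq0,\qquad \Omega_L=L\Omega,\qquad M=L^{1/20}.
\]
By scaling and min-max, $N_\gamma(\sigma)$ is the largest dimension of a subspace of $H^1(\Omega_L)$ on which
\begin{equation}\label{eqn:form}
\int_{\Omega_L}(|\nabla u|^2-E|u|^2)-\int_{\pa\Omega_L}|u|^2
\end{equation}
is negative. We write $\cN(P,E)$ for the number of eigenvalues of an operator $P$ below $E$. Constants $c,C>0$ do not depend on $L$ or $E$, and $L$ is always large.

Fix a large constant $K$ and $\iota\in\{0,1\}$. Given a domain $U$, let $\varrho$ be the distance to $\pa U$. The \emph{layer operator} of $U$ acts on $U\cap\{\varrho<KM\}$, has the Dirichlet condition on $\{\varrho=KM\}$, and has quadratic form
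\[
\int(|\nabla u|^2-\iota V|u|^2)-\int_{\pa U}|u|^2,\qquad V=\Big(\frac{\pi}{2\log K}\Big)^2\varrho^{-2}\,1_{\{M<\varrho<KM\}}.
\]
Let $P^\iota$ be the layer operator of $\Omega_L$.

\begin{lem}\label{lem:bracket}
If $K$ is large, then $\cN(P^0,E)\leq N_\gamma(\sigma)\leq\cN(P^1,E)$.
\end{lem}
\begin{proof}[Proof of Lemma \ref{lem:bracket}]
The first inequality is Dirichlet bracketing. For the second, let $\Theta$ equal $\frac\pi2\log(\varrho/M)/\log K$, truncated to $[0,\frac\pi2]$, so that $|\nabla\Theta|^2=V$. Then \eqref{eqn:form} is the sum of the values, at $u\cos\Theta$ and at $u\sin\Theta$, of the same form with the potential $-V$ added. The second value is non-negative by Hardy's inequality in $H^1_0(\Omega_L)$, whose constant is dilation invariant. Hence $u\mapsto u\cos\Theta$ maps a negative subspace for \eqref{eqn:form} injectively to a negative subspace for $P^1-E$.
\end{proof}

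All that follows holds for both values of $\iota$, so we write $P=P^\iota$. By the trace inequality, there is a constant $C_0$ such that $P$, the Robin Laplacian of $\Omega_L$, and the model operators at the edges are all bounded below by $2-C_0$. We may assume that $E\geq1-C_0$, since otherwise all terms in Theorem \ref{thm:main} vanish.

Let $e_1<e_2<\cdots$ be the eigenvalues of the layer operator of the half-line. Let $W=\{0<\theta<2\alpha\}$ be a planar sector and $P_W$ its layer operator. On each side of $W$ we use coordinates $(s,y)$, where $s$ runs along the side from the vertex and $y$ is the inward normal coordinate. For $s\geq CM$ the layer consists of two strips $\{0<y<KM\}$. Let $W^X$ be the layer with the parts $s\geq X$ of both strips removed, and let $P_{W,X}$ be the operator on $W^X$ with the Dirichlet condition at $s=X$. Define
\[
\Xi^L(E')=\cN(P_{W,L},E')-\sum_m\Big(\frac{2L}\pi(E'-e_m)_+^{1/2}-\frac12\,1_{\{E'>e_m\}}\Big).
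\]

\begin{prop}\label{prop:sector}
Fix $\alpha\in(0,\pi)$ and let $K$ be large. There is $c_0>0$ such that the following hold.
\begin{enumerate}
\item[1.] $e_1=-1+O(e^{-cM})$, $e_2>c_0M^{-2}$, and $|\Xi^L(E')|\leq C$ for $E'\leq c_0M^{-2}$.
\item[2.] As $L\to\infty$, $\Xi^L(E')$ converges to $\Xi_\alpha(|E'|^{-1/2})$ weak-$*$ in $L^\infty(-\infty,0)$.
\end{enumerate}
\end{prop}

We need two lemmas. Fix $\delta>0$ so small that the regions $\{0<y<2\delta s\}$ of the two sides are disjoint subsets of $W$ on which $\varrho=y$. For $0<\beta<1$, write $1/\beta=\cosh t$ and $k=\tanh t=\sqrt{1-\beta^2}$. For a function $u$, and a height $D(s)$ to be specified, define on the side $\theta=0$
\begin{equation}\label{eqn:flux}
I(s)=\int_0^{D(s)}e^{-iks-y}\,(\pa_su+iku)\,dy .
\end{equation}
This is the Wronskian of $u$ with the surface wave $e^{-iks-y}$.

\begin{lem}\label{lem:wave}
Let $u$ be a real, bounded weak solution of $\Delta u=\beta^2u$ in $W$ with $\pa_\nu u=u$. Assume that $u$ is even $(+)$ or odd $(-)$ about the bisector.
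\begin{enumerate}
\item[1.] If $0<\beta<1$ and $D(s)=\delta s$, then $\lim_{s\to\infty}I(s)$ is a real multiple of $e^{i\vartheta_\pm(t)}$. It vanishes only if $u=0$.
\item[2.] If $\beta>1$ and $u\neq0$, then $u$ is even, it is unique up to a factor, and $\arcsin(1/\beta)=(2m-1)\alpha$ for some $m\geq1$.
\end{enumerate}
\end{lem}
\begin{proof}[Proof of Lemma \ref{lem:wave}]
In polar coordinates let $u_z=e^{-\beta r\cos(\theta-z)}$, which also solves $\Delta u_z=\beta^2u_z$. On any ray of $\overline W$ with $|\theta-\Re z|<\pi/2$, set
\[
G(z)=\int_0^\infty(u\,\pa_\theta u_z-u_z\,\pa_\theta u)\,\frac{dr}r .
\]
By Green's formula this does not depend on the ray, so $G$ is holomorphic in $-\frac\pi2<\Re z<2\alpha+\frac\pi2$. It is real on the real axis. Since $u$ is H\"older continuous, on interior rays $|\nabla u|\leq C(1+r^{a-1})$ for some $a>0$. Using such rays, we see that $G$ is bounded on $0\leq\Re z\leq\alpha$. The ray $\theta=0$ and the symmetry of $u$ give
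\begin{equation}\label{eqn:G}
G(z)=(1-\beta\sin z)\int_0^\infty u(s,0)e^{-\beta s\cos z}\,ds\quad(|\Re z|<\tfrac\pi2),\qquad G(2\alpha-z)=\mp G(z).
\end{equation}

Set $z_0=\pi/2$ if $\beta<1$. If $\beta>1$, set $z_0=\arcsin(1/\beta)$ and $t=i(\frac\pi2-z_0)$, so that again $\cosh t=1/\beta$. The function
\[
\Lambda(z)=\int_0^\infty\frac{\cos(t\tau)\,\big(\cosh(\tau(z-\alpha))-1\big)}{\tau\cosh(\frac{\pi\tau}2)\sinh(\alpha\tau)}\,d\tau
\]
is holomorphic in $-z_0<\Re z<2\alpha+z_0$ and is even about $\alpha$. For $|\Re z|<z_0$,
\[
\Lambda(z)-\Lambda(-z)=-2\int_0^\infty\frac{\cos(t\tau)\sinh(\tau z)}{\tau\cosh(\frac{\pi\tau}2)}\,d\tau=\log\frac{1-\beta\sin z}{1+\beta\sin z},
\]
since both expressions vanish at $0$ and have derivative $-\sec(z+it)-\sec(z-it)$. Near $\tau=0$, the real part of the integrand of $\Lambda$ is $(\cos(\tau\Im z)-1)/(\alpha\tau^2)+O(1)$. Therefore $\Re\Lambda(z)=-\mu|\Im z|+O(1)$ for $0\leq\Re z\leq\alpha$.

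By \eqref{eqn:G}, the function $Ge^{-\Lambda}$ is even about $0$ and is odd or even about $\alpha$. It thus extends to an entire function of period $4\alpha$ that is $O(e^{\mu|\Im z|})$. Expanding it in a Fourier series, we find
\[
G=a\,e^{\Lambda}\cos(\mu z)\ \text{ if $u$ is even},\qquad G=a\,e^{\Lambda}\ \text{ if $u$ is odd},
\]
with $a\in\R$. If $a=0$, then by \eqref{eqn:G} the Cauchy data of $u$ vanish on a side, and so $u=0$.

If $\beta>1$, then \eqref{eqn:G} gives $G(z_0)=0$, and Part 2 follows. If $\beta<1$, take $z=\frac\pi2-it$. Then $u_z=e^{-iks-y}$ satisfies the Robin condition on $\theta=0$. Green's formula in the triangle $\{0<y<\delta s'\,,\ s'<s\}$ shows that $I(s)\to G(\frac\pi2-it)$. Finally, $\Im\Lambda(\frac\pi2-it)=\vartheta_-(t)$ and
\[
\cos\big(\mu(\tfrac\pi2-it)\big)=\tfrac12e^{\mu t+i\pi\mu/2}\big(1+e^{-2\mu t-i\pi\mu}\big)\neq0,
\]
which proves Part 1.
\end{proof}

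\begin{lem}\label{lem:gap}
Let $\eps>0$, and let $(\alpha,k)$ range over a compact subset of $(0,\pi)\times(0,1)$. For large $L$ and $L/2\leq X\leq2L$, if $\operatorname{dist}(kX+\vartheta_\pm,\pi\mathbb Z)\geq\eps$, then $k^2-1$ is not an eigenvalue of $P_{W,X}$ of parity $\pm$.
\end{lem}
\begin{proof}[Proof of Lemma \ref{lem:gap}]
Otherwise there is a sequence $L\to\infty$ with real eigenfunctions $u_L$, normalized by $\sup|u_L|=1$, along which $\alpha$, $k$ and $e^{ikX}$ converge. Since $V\leq M^{-2}$, the maximum principle shows that $|u_L(x_L)|=1$ at some point $x_L$ of the side $\theta=0$. Extend $u_L$ oddly across $s=X$. Near $\pa W$ these functions satisfy uniform H\"older bounds, and uniform $C^{1,a}$ bounds away from the vertex.

Define $I_L$ by \eqref{eqn:flux} with $D(s)=\min(\delta s,M)$. Since $V=0$ for $y<D(s)$, Green's formula gives
\begin{equation}\label{eqn:IL}
I_L(s)=I_L(X)+O(e^{-cs})+O(Le^{-cM}),\qquad 1\leq s\leq X.
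\end{equation}
As $u_L=0$ at $s=X$, we have $I_L(X)=a_Le^{-ikX}$ with $a_L$ real and bounded.

Pass to a subsequence along which $a_L\to a$ and $u_L\to u$ locally uniformly. By Lemma \ref{lem:wave} and \eqref{eqn:IL}, $a\lim e^{-ikX}$ is a real multiple of $e^{i\vartheta_\pm}$. Our hypothesis then forces $a=0$, and hence $u=0$. In particular $|x_L|\to\infty$.

The translates of $u_L$ by $x_L$ therefore subconverge to a non-zero bounded solution of the Robin problem in a half-plane. By the Fourier transform in $s$, this solution is $(A\cos ks+B\sin ks)e^{-y}$, whose Wronskian with $e^{-iks-y}$ is non-zero. But $I_L(|x_L|)\to0$ by \eqref{eqn:IL}, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sector}]
\emph{Part 1.} Let $Q$ be the form of $P_{W,L}-E'$ on real functions, where $-C_0\leq E'\leq c_0M^{-2}$. Let $D(s)=\min(\delta s,M)$ and $\phi=e^{-y}\chi(y/D(s))$, where $0\leq\chi\leq1$ is smooth, equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. Fix a large constant $s_1$. For $u$ in the form domain, define on each side
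\[
F(s)=-2\int_0^\infty u\,\pa_y\phi\,dy,\qquad s_1\leq s\leq L .
\]
We restrict $u$ to a subspace of bounded codimension on which $F(s_1)=0$ on both sides and
\[
\int_{\pa W\cap\{r<s_1\}}u^2\leq\frac12\int_{W\cap\{r<s_1\}}|\nabla u|^2 .
\]
This is possible because the trace map is compact. Extend $F$ by zero and let $v=u-\sum F\phi$, where the sum is over the two sides. Since $-2\int\phi\,\pa_y\phi\,dy=1$, for $s\geq s_1$ we have
\begin{equation}\label{eqn:constraint}
\int v\,\pa_y\phi\,dy=0,\qquad\text{that is,}\qquad v(s,0)=-\int\phi\,\pa_yv\,dy .
\end{equation}
By Cauchy--Schwarz, $\int_{\pa W}v^2\leq\frac12\int|\nabla v|^2$. The sector is a Lipschitz epigraph, so the one-dimensional Hardy inequality gives $\int v^2(1+\varrho)^{-2}\leq C\int|\nabla v|^2+C\int_{\pa W}v^2$. For $K$ large and $c_0$ small it follows that
\[
Q(v)\geq c\norm{v}_*^2,\qquad \norm{v}_*^2:=\int|\nabla v|^2+\int\frac{v^2}{(1+\varrho)^2}.
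\]

The functions $\phi+\pa_y\phi$, $\pa_s\phi$ and $\pa_s\pa_y\phi$ are $O(e^{-y})$ and are supported in $D/2\leq y\leq D$. Up to terms containing these functions, $Q(F\phi,v)$ vanishes by \eqref{eqn:constraint} and its $s$-derivative. Thus, with $w=e^{-cD}$, $k^2=1+E'$ and $'=\pa_s$,
\begin{align*}
|Q(F\phi,v)|^2&\leq C\norm{v}_*^2\int w(F^2+F'^2),\\
\Big|2Q(F\phi)-\int(F'^2-k^2F^2)\Big|&\leq C\int w(F^2+F'^2).
\end{align*}
These constants do not depend on $s_1$. Define
\[
Q_\pm(F)=\int_{s_1}^L(1\pm Cw)F'^2-(k^2\mp Cw)F^2\qquad\text{on }H^1_0(s_1,L),
\]
with $s_1$ chosen so that $Cw\leq\frac12$. We have shown that $2Q(u)\geq\sum Q_-(F)$ and $2Q(F\phi)\leq Q_+(F)$. So, up to $O(1)$, $\cN(P_{W,L},E')$ lies between twice the negative index of $Q_+$ and twice that of $Q_-$.

Each index is the number of zeros of a solution of the associated Sturm--Liouville equation. Note that $\int_0^Lsw\,ds\leq C$. On $s\leq1/k$, or on the whole interval if $k^2\leq0$, Bargmann's bound allows only $O(1)$ zeros. For $s\geq1/k$, the Pr\"ufer angle of the vector $((1\pm Cw)F',kF)$ has derivative $k+O(sw)$. Hence
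\[
\cN(P_{W,L},E')=\frac{2L}\pi(1+E')_+^{1/2}+O(1).
\]
The same decomposition on a single interval, with $D=M$, gives the claims on $e_1$ and $e_2$. The bound on $\Xi^L$ follows.

\emph{Part 2.} The Robin Laplacian of $W$ has essential spectrum $[-1,\infty)$ \cite{KP}. Ursell \cite{Ur} constructed an eigenfunction with eigenvalue $-\sin^{-2}((2m-1)\alpha)$ for each $m\geq1$ with $(2m-1)\alpha<\pi/2$. By Lemma \ref{lem:wave}, these eigenvalues are simple and there are no others below $-1$. Since the sets $W^L$ exhaust $W$ and $0\leq V\leq M^{-2}$, min-max gives $\Xi^L(E')\to\Xi_\alpha(|E'|^{-1/2})$ for all but finitely many $E'<-1$.

Now let $E'=k^2-1$, with $k$ in a compact subset of $(0,1)$. Fix a parity and suppose that $\operatorname{dist}(kL+\vartheta_\pm,\pi\mathbb Z)\geq\eps$. Move the angle from $\alpha$ to $\pi/2$, and move $X$ from $L$ so that $kX+\vartheta_\pm$ stays constant. The eigenvalues vary continuously, and by Lemma \ref{lem:gap} none of this parity crosses $E'$. At the angle $\pi/2$ we have $\vartheta_-=0$ and $\vartheta_+=\pi/2$, and variables separate. The number of eigenvalues of parity $\pm$ below $E'$ is therefore $\lfloor(kL+\vartheta_\pm)/\pi\rfloor$.

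Outside a set of $k$ of measure $O(\eps)$, this gives
\[
\Xi^L(E')=\frac{\vartheta_++\vartheta_-}\pi+\frac12-\sum_\pm\Big\{\frac{kL+\vartheta_\pm}\pi\Big\}+o(1).
\]
Each fractional part tends weakly to $\frac12$. Since $\Xi^L$ is bounded and $\eps$ is arbitrary, the proof is complete.
\end{proof}

\section{Estimates on the smoothed counting function}\label{sec:smooth}

In this section we compute the counting function of $P$ after smoothing on the scale $(\eps L)^{-1}$. Fix $K$ and $c_0$ so that Proposition \ref{prop:sector} holds for every edge. With $\Xi^L_\ell$ denoting the function $\Xi^L$ for the angle $\alpha_\ell$, set
\[
J^L_\ell(E')=\int_{\R^{d-2}}\Xi^L_\ell(E'-|\eta|^2)\frac{d\eta}{(2\pi)^{d-2}},\qquad
J_\ell(E')=\int_{\R^{d-2}}\Xi_{\alpha_\ell}\big((|\eta|^2-E')^{-1/2}\big)\frac{d\eta}{(2\pi)^{d-2}}.
\]
The function $J^L_\ell$ is a constant times the convolution of $\Xi^L_\ell$ with $x_+^{(d-4)/2}$, which is locally integrable. By Proposition \ref{prop:sector}, the $J^L_\ell$ are therefore bounded and equicontinuous on $E'\leq c_0M^{-2}$, and they converge to $J_\ell$ uniformly on $E'\leq0$. The edge term of Theorem \ref{thm:main} is $L^{d-2}\sum|\ell|J_\ell(E)$.

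Let $\omega(E')=(E'+C_0)^{1/2}$. Fix an even Schwartz function $\rho$ with $\int\rho=1$, and an even function $p$ with $p(x)\asymp(1+|x|)^{-100d}$ and $|p'|\leq Cp$, both with Fourier transform supported in $[-1,1]$. (To obtain $p$, convolve $(1+|x|)^{-100d}$ with a non-negative Schwartz function with this Fourier support.) For $L^{1/3}\leq r\leq cL$, define
\[
g_r(E')=\int_{-\omega(E)}^{\omega(E)}r\rho\big(r(\omega(E')-x)\big)dx,\qquad
p_r(E')=\sum_\pm p\big(r(\omega(E')\pm\omega(E))\big).
\]
Thus $g_r$ is a smoothing of $1_{(-\infty,E)}$, and $p_r$ is a bump of width $1/r$ at $E$. We have $|g_r-g_{r/2}|\leq Cp_r$, and $p_r\leq Cp_{r'}$ for $r'\leq r$. We say that $f$ has \emph{range} $r$ if it is an even function of $\omega$ with Fourier transform supported in $[-r,r]$. Below, $f$ is one of $g_r$, $p_r$ and $g_r-g_{r/2}$, all of which have range $r$.

We use two standard facts about $P$ and the model operators. First, $\cos(t\,\omega(P))$ propagates with speed at most one \cite{Si}. So, on functions supported in a given set, $f(P)$ depends only on the operator in the $r$-neighborhood of that set. Second, the kernel of $(P+C_0)^{-d}$ is bounded uniformly in $L$. This follows from Moser's iteration for the heat equation, which uses only the trace and Sobolev inequalities. Since $rM^{-2}\geq L^{7/30}$, energies above $c_0M^{-2}$ contribute $O(L^{-10d})$ to all the traces below, and we ignore them.

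Define
\begin{gather*}
a_0(f)=\sum_m\int_{\R^{d-1}}f(e_m+|\xi|^2)\frac{d\xi}{(2\pi)^{d-1}},\qquad a_\ell(f)=-\int f'J^L_\ell\,dE',\\
\tilde f(E')=\int_{\R^{d-2}}f(E'+|\eta|^2)\frac{d\eta}{(2\pi)^{d-2}}.
\end{gather*}
Here $a_0(f)$ is the trace of $f$ per unit area for the layer operator of a half-space. Since $d\geq3$,
\begin{equation}\label{eqn:abounds}
|a_0(g_r)|\leq C,\qquad a_0(p_r)\leq C/r,\qquad |a_\ell(f)|\leq C .
\end{equation}

\begin{lem}\label{lem:wedge}
Let $W$ be the cross-section at $\ell$, and let $X\geq r+CM$. For the layer operator of the wedge $W\times\R^{d-2}$, the trace of $f$ over $W^X$, per unit measure of the edge, is
\[
\tr\big(1_{W^X}\tilde f(P_W)\big)=2Xa_0(f)+a_\ell(f).
\]
\end{lem}
\begin{proof}[Proof of Lemma \ref{lem:wedge}]
The left-hand side comes from the Fourier transform along the edge. By finite propagation speed, it differs from $2Xa_0(f)$ by a quantity independent of $X$, so we may take $X=L/2$. Compare with the operator on $W^L\times\R^{d-2}$. Over $W^{L/2}$ the two traces agree. By the method of images, each of the two remaining strips contributes $\frac L2a_0(f)-\frac14\sum_m\tilde f(e_m)$. Therefore
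\[
\tr\big(1_{W^{L/2}}\tilde f(P_W)\big)-La_0(f)=\tr\tilde f(P_{W,L})-2La_0(f)+\frac12\sum_m\tilde f(e_m).
\]
The right-hand side equals $-\int\tilde f'\,\Xi^L_\ell\,dE'=a_\ell(f)$.
\end{proof}

Let $\Sigma_r$ and $\mathcal E_r$ be the $r$-neighborhoods of $L\Sigma$ and of the union of the edges of $\Omega_L$. For suitable constants $1\ll C_1\ll C_2\ll C_3$, we divide the layer at scale $r$ into three kinds of pieces:
\begin{itemize}
\item \emph{slabs}, lying over the points of a face at distance at least $C_1r$ from its boundary;
\item \emph{prisms} $W^{C_1r}\times(L\ell\setminus\Sigma_{C_2r})$, one for each edge;
\item a remainder $Z_r\subset\Sigma_{C_3r}$.
\end{itemize}
In the $r$-neighborhood of a slab or a prism, $P$ is the layer operator of a half-space or a wedge. Together these pieces miss area $O(L^{d-3}r^2)$ of the faces and measure $O(L^{d-3}r)$ of the edges. Lemma \ref{lem:wedge} and \eqref{eqn:abounds} thus give
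\begin{equation}\label{eqn:split}
\begin{split}
\tr f(P)={}&L^{d-1}|\pa\Omega|\,a_0(f)+L^{d-2}\sum_\ell|\ell|\,a_\ell(f)\\
&+\tr(1_{Z_r}f(P))+O\big(L^{d-3}r\,(1+r|a_0(f)|)\big).
\end{split}
\end{equation}

\begin{lem}\label{lem:local}
For $L^{1/3}\leq X\leq r\leq cL$,
\begin{align}
\tr\big(1_{\Sigma_{C_3r}}p_r(P)\big)&\leq CL^{d-2}\big(r/L+L^{-1/4}\big),\label{eqn:vertex}\\
\tr p_r(P)&\leq CL^{d-1}/r,\label{eqn:total}\\
\tr\big(1_{\mathcal E_X}p_r(P)\big)&\leq CL^{d-2}\big(r/L+L^{-1/4}+(X/r)^{1/2}\big).\label{eqn:edge}
\end{align}
\end{lem}
\begin{proof}[Proof of Lemma \ref{lem:local}]
The part of the layer in $\Sigma_{2C_3L^{1/3}}$ has volume at most $CL^{d-3}L^{2/3}M\leq CL^{d-2-1/4}$, and the kernel of $p_r(P)$ is bounded. For dyadic $r'$ between $L^{1/3}$ and $r$, the set $\Sigma_{2C_3r'}\setminus\Sigma_{C_3r'}$ is covered by parts of slabs at scale $r'$ with total area $O(L^{d-3}r'^2)$, and by parts of prisms with total edge measure $O(L^{d-3}r')$. Since $0\leq p_r\leq Cp_{r'}$, this set contributes $O(L^{d-3}r')$ by Lemma \ref{lem:wedge} and \eqref{eqn:abounds}. Summing proves \eqref{eqn:vertex}. Then \eqref{eqn:total} follows from \eqref{eqn:split}.

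For \eqref{eqn:edge}, it remains to bound the contribution of the prisms at scale $r$. This is at most $CL^{d-2}\sum_\ell\tr(1_{W^{2X}}\tilde p_r(P_W))$. For bounded $E'$, integration in $\eta$ gives
\[
\tilde p_r(E')\asymp\begin{cases}r^{-1}(E-E'+r^{-1})^{(d-4)/2},&E'\leq E,\\ r^{1-d/2}(1+r(E'-E))^{d/2-1-100d},&E'\geq E.\end{cases}
\]
Hence $\tilde p_r\leq C(X/r)^{1/2}\tilde p_X$. By Lemma \ref{lem:wedge} and \eqref{eqn:abounds}, $\tr(1_{W^{2X}}\tilde p_X(P_W))\leq C$, and \eqref{eqn:edge} follows.
\end{proof}

\begin{prop}\label{prop:smooth}
There is a constant $C$ such that, for each small fixed $\eps>0$,
\[
\Big|\tr g_{\eps L}(P)-L^{d-1}|\pa\Omega|\,a_0(g_{\eps L})-L^{d-2}\sum_\ell|\ell|J_\ell(E)\Big|\leq(C\eps+o(1))L^{d-2}.
\]
\end{prop}
\begin{proof}[Proof of Proposition \ref{prop:smooth}]
Write $g_{\eps L}=g_{r_0}+\sum_r(g_r-g_{r/2})$, where $L^{1/3}\leq r_0<2L^{1/3}$ and $r$ runs through $2r_0,4r_0,\dots,\eps L$. Apply \eqref{eqn:split} to each term at its own scale. For $g_{r_0}$, the last two terms of \eqref{eqn:split} are $O(L^{d-2-1/4})$ by the volume bound above. For $g_r-g_{r/2}$, they are $O(L^{d-3}r+L^{d-2-1/4})$ by \eqref{eqn:abounds} and \eqref{eqn:vertex}. These errors sum to at most $(C\eps+o(1))L^{d-2}$. Finally, $-g_{\eps L}'$ is an approximate identity at $E$, and so $a_\ell(g_{\eps L})=J_\ell(E)+o(1)$.
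\end{proof}

\section{Estimates in short spectral windows}\label{sec:window}

In this section we remove the smoothing and prove Theorem \ref{thm:main}. It suffices to consider a sequence $L\to\infty$ along which $E\to E_\infty\in[1-C_0,0]$, and we pass to subsequences freely. Let $\cP=L(P-E)$, and define measures on $\R$ by
\[
\int\psi\,d\nu_L=L^{2-d}\tr\psi(\cP),\qquad \int\psi\,d\nu^0_L=L\,|\pa\Omega|\,a_0\big(\psi(L(\,\cdot-E))\big).
\]
By \eqref{eqn:total}, we have $\int(1+|x|)^{-100d}d\nu_L\leq C$, and $\limsup\nu_L([-S,S])\leq CS$ for $S\geq1$. By \eqref{eqn:abounds}, the same holds for $\nu^0_L$. We may thus assume that $\nu_L\to\nu$ and $\nu_L^0\to\nu^0$ against rapidly decreasing continuous functions. On bounded sets, $\nu_L^0$ has density proportional to $(E+x/L-e_1)_+^{(d-3)/2}$. So $\nu^0$ has a bounded density, which is constant if $E_\infty>-1$.

\begin{prop}\label{prop:window}
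The measure $\nu-\nu^0$ is a constant multiple of Lebesgue measure.
\end{prop}

We deduce the theorem first and prove the proposition afterwards.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\eps>0$, and let $h_L(x)=1_{\{x<0\}}-g_{\eps L}(E+x/L)$. Then
\begin{align*}
&\cN(P,E)-L^{d-1}|\pa\Omega|\,a_0(1_{(-\infty,E)})\\
&\qquad=\tr g_{\eps L}(P)-L^{d-1}|\pa\Omega|\,a_0(g_{\eps L})+L^{d-2}\int h_L\,d(\nu_L-\nu_L^0).
\end{align*}
On the supports of the measures, the functions $h_L$ decrease rapidly, uniformly in $L$. They converge locally uniformly to
\[
1_{\{x<0\}}-\int_{\eps x/(2\omega(E_\infty))}^\infty\rho,
\]
which is odd and is continuous except at $0$. By Proposition \ref{prop:window}, $\nu$ and $\nu^0$ have no atoms, and $\int h_L\,d(\nu_L-\nu_L^0)\to0$. Applying Proposition \ref{prop:smooth} and letting $\eps\to0$, we obtain
\[
\cN(P,E)=\frac{|B^{d-1}|\,|\pa\Omega|}{(2\pi)^{d-1}}L^{d-1}(E-e_1)_+^{\frac{d-1}2}+L^{d-2}\sum_\ell|\ell|J_\ell(E)+o(L^{d-2}).
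\]
Here $e_1=-1+O(e^{-cM})$, and the formula holds for both $\iota=0$ and $\iota=1$. Lemma \ref{lem:bracket} completes the proof.
\end{proof}

To prove Proposition \ref{prop:window}, we use the normalized Hilbert--Schmidt norm $\norm{Y}_2^2=L^{2-d}\tr Y^*Y$, and we write $U(\tau)=e^{-i\tau\cP}$ and $\Pi_S=1_{[-S,S]}(\cP)$. For $\eps S\leq1$ we have $\Pi_S\leq Cp_{\eps L}(P)$. Taking $X=\eps^2L$ and $r=\eps L$ in \eqref{eqn:edge} shows that the states in the window do not concentrate on the edges:
\begin{equation}\label{eqn:noedge}
\lim_{\eps\to0}\limsup_{L\to\infty}\norm{1_{\mathcal E_{\eps L}}\Pi_S}_2=0 .
\end{equation}

Let $h=1/L$, and parametrize the faces of $\Omega_L$ by $Lx$ with $x\in\pa\Omega$. Let $a(x,\xi)$ be a symbol whose $x$-support is compact in an open face. We set $\Op(a)=a(x,hD_x)\tilde\chi(x)$, where $\tilde\chi$ is a cutoff in the open face equal to $1$ near this support. This operator acts on the layer over the face and does not affect the normal variable. There $P$ is the sum of $-h^2\Delta_x$ and an operator in the normal variable. So, for compactly supported $a$, the semiclassical calculus \cite{Zw} gives
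\begin{equation}\label{eqn:commutator}
i[\cP,\Op(a)]=\Op(2\xi\cdot\nabla_xa)+O(h).
\end{equation}

Next, $\norm{\Op(a)\Pi_S}_2^2\leq CL^{2-d}\tr(\Op(a)p_{\eps L}(P)\Op(a)^*)$. If $\eps$ is small, depending on $S$ and on the support of $\tilde\chi$, this trace can be computed in the half-space. This gives
\begin{equation}\label{eqn:interior}
\norm{\Op(a)\Pi_S}_2^2\leq CL\iint|a(x,\xi)|^2\,p_{\eps L}(e_1+|\xi|^2)\,dx\,d\xi+o(1).
\end{equation}
The same bound holds if a polynomial of degree at most one in $\xi$ is added to $a$.

The main case is $E_\infty>-1$, which we assume in the next three lemmas. Let $k=(1+E_\infty)^{1/2}$, and let $Z$ be the set of $(x,\xi)$ with $x$ in an open face and $|\xi|=k$, equipped with Liouville measure. A \emph{branch} moves with velocity $2\xi$ until it hits an edge. It then keeps the component $\eta$ of $\xi$ along the edge, and leaves into either one of the two adjacent faces. A branch stops if it meets $\Sigma$.

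\begin{lem}\label{lem:rays}
In bounded time, the branches issued from a point of $Z$ have finitely many hits in total. For almost every $q\in Z$, no branch issued from $q$ meets $\Sigma$ or returns to $q$.
\end{lem}
\begin{proof}[Proof of Lemma \ref{lem:rays}]
If the first claim fails, then by K\"onig's lemma some branch has infinitely many hits, accumulating at a time $\tau_*$ and a point $x_*$. Shortly before $\tau_*$, all the faces and edges that it meets contain $x_*$. The derivative of $|x-x_*|^2$ is then continuous at each hit, because $x-x_*$ is tangent to the edge. So $|x-x_*|^2=4k^2(\tau-\tau_0)^2+b^2$ for constants $\tau_0$ and $b$, where $b$ is the distance from $x_*$ to the line of any segment. Letting $\tau\to\tau_*$ gives $b=0$. But a segment that heads straight for $x_*$ in an open simplex has no hit before $x_*$. This is a contradiction.

There are countably many finite sequences of edges and faces, so for the second claim we may fix one. Unfold the branch into a straight line in the plane $\R^{d-1}$ of the initial face. To meet $\Sigma$, the line must meet a fixed set of codimension two, which happens only for a null set of $q$. To return at time $\tau>0$, we need $O\xi=\xi$ and $O(x+2\tau\xi)+v=x$, for a fixed orthogonal map $O$ and a fixed vector $v$. If $O\neq Id$, then $\xi$ lies in a proper subspace. If $O=Id$, then $\xi$ is parallel to $v\neq0$. Since $d\geq3$, both conditions define null sets.
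\end{proof}

Call a family of operators $Y=Y_L$ \emph{admissible} if $\norm{Y}+\norm{Y}_2+\norm{\cP Y}_2\leq C$. This property is preserved by $U(\tau)$ and, by \eqref{eqn:commutator}, by $\Op(a)$ for compactly supported $a$. Along a subsequence, $Y$ has a non-negative defect measure $m$, given by $L^{2-d}\tr(Y^*\Op(a)Y)\to\int a\,dm$. We say that $Y$ is \emph{carried} by a set if all its defect measures are concentrated on that set.

\begin{lem}\label{lem:measure}
If $Y$ is admissible, then $m$ is concentrated on $Z$, it is absolutely continuous there, and $m(Z)=\lim\norm{Y}_2^2$.
\end{lem}
\begin{proof}[Proof of Lemma \ref{lem:measure}]
Since $\norm{(1-\Pi_S)Y}_2\leq C/S$, for any bounded operator $B$ we have
\[
\norm{BY}_2\leq C\norm{B\Pi_S}_2+C\norm{B}/S .
\]
By \eqref{eqn:interior}, $\int|a|^2dm\leq C'\int_Z|a|^2+CS^{-2}\sup|a|^2$, where $C'$ depends only on $S$ and on a compact subset of the open face containing the $x$-support of $a$. As $S$ is arbitrary, the first two claims follow. In the same way, \eqref{eqn:interior} shows that no mass escapes to large $\xi$, and \eqref{eqn:noedge} shows that none escapes to the edges.
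\end{proof}

\begin{lem}\label{lem:propagate}
Let $\tau>0$, let $b$ be a compactly supported symbol, and let $Y$ be admissible and carried by a compact set $\mathcal K\subset Z$. Suppose that no branch issued from $\mathcal K$ meets $\Sigma$ during $[0,\tau]$, and that none lies in $\supp b$ at time $\tau$. Then $\norm{\Op(b)U(\tau)Y}_2\to0$.
\end{lem}
\begin{proof}[Proof of Lemma \ref{lem:propagate}]
By \eqref{eqn:commutator} and equicontinuity, along a subsequence $U(t)Y$ has a defect measure $m_t$ for every $t$, and
\begin{equation}\label{eqn:transport}
\frac d{dt}\int a\,dm_t=\int(\pa_ta+2\xi\cdot\nabla_xa)\,dm_t
\end{equation}
for smooth $a(t,x,\xi)$ with compact support in the open faces. By Lemma \ref{lem:measure}, the total mass of $m_t$ is constant.

We extend \eqref{eqn:transport} across an edge. Near a point of the edge outside $\Sigma$, use coordinates $x=(s,z)$ and $\xi=(\zeta,\eta)$ on both faces, where $s\geq0$ is the distance to the edge. Consider the operator $\chi\,a_0(z,hD_z)$ on the layer, properly supported in $z$. Here $a_0$ has small compact support in $z$ and compact support in $\eta$, and $\chi$ equals $1$ near the edge and is a cutoff function of $s$ over both faces. In this region, $P$ is the sum of $P_W$ and $-h^2\Delta_z$. So the operator preserves the domain of $P$, and $i$ times the commutator of $\cP$ with it is
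\[
\chi\,(2\eta\cdot\nabla_za_0)(z,hD_z)+2\chi'(s)\,a_0(z,hD_z)\,hD_s+O(h).
\]
The first term is bounded, and no mass is lost at the edge. The second is supported in the open faces, and it passes to the limit because admissibility bounds $\norm{hD_sU(t)Y}_2$ there. Hence \eqref{eqn:transport} holds for $a=\chi(s)a_0(z,\eta)$, and also when $a_0$ depends on $t$.

Now let $a$ be smooth up to the edge, supported near the chosen point, and equal at $s=0$ to the same function $a_0(t,z,\eta)$ on both faces. Then \eqref{eqn:transport} holds for $a-\chi(s/\eps)(a-a_0)$. These functions have bounded derivatives and agree with $a$ for $s\geq C\eps$. By dominated convergence, \eqref{eqn:transport} holds for $a$.

Suppose in addition that $0\leq a\leq1$ and $\pa_ta+2\xi\cdot\nabla_xa=0$ on $Z$. If $m_t$ is concentrated on $\{a=1\}$ at one time, then conservation of mass shows that it remains so. Inside a face, this says that $m_t$ follows the straight flow. For a hit at time $t_1$ and position $z_1$ with tangential momentum $\eta_1$, where necessarily $|\eta_1|<k$, we use on both faces
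\[
a=\psi_0\Big(t-\frac{s}{2\zeta},\ z-2t\eta,\ \eta\Big),\qquad |t-t_1|\leq\eps .
\]
Here $0\leq\psi_0\leq1$ equals $1$ near $(t_1,z_1-2t_1\eta_1,\eta_1)$ and has arbitrarily small support. It follows that a family carried close enough to the incoming ray at time $t_1-\eps$ stays, up to time $t_1+\eps$, in a prescribed neighborhood of that ray and the two outgoing rays at the corresponding times.

Finally, suppose that an admissible family $Y'$ is carried by a compact subset of $Z$ near which $\sum a_i=1$. By Lemma \ref{lem:measure}, $\norm{Y'-\sum\Op(a_i)Y'}_2\to0$, and each $\Op(a_i)Y'$ is admissible and carried by $\supp a_i$. So we may split the family after each hit and follow the two outgoing rays separately. Induction on the number of hits, which is finite by Lemma \ref{lem:rays}, proves the lemma for families carried by a small neighborhood of any point of $\mathcal K$. A partition of unity on $\mathcal K$ completes the proof.
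\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:window}]
\emph{The case $E_\infty>-1$.} Let $\psi(x)=\int\hat\psi(\tau)e^{-i\tau x}d\tau$ with $\hat\psi\in C_c^\infty(0,\infty)$. We claim that $\int\psi\,d\nu=0$. Given this and its complex conjugate, the Fourier transform of $\nu$ is supported at the origin. So $\nu$ has a polynomial density, which is constant because $\nu([-S,S])\leq CS$.

Factor $\psi=\psi_1\psi_2$ with $\psi_1=(1+x^2)^{-50d}$. Then $\psi_1(\cP)$ is admissible and $\norm{\psi_2(\cP)}_2\leq C$. By Lemma \ref{lem:rays}, and since all hits are transversal, almost every point of $Z$ has a neighborhood $\mathcal O$ with the following property: branches issued from $\mathcal O$ avoid $\Sigma$ up to time $\max\supp\hat\psi$, and lie outside $\mathcal O$ at all times in $\supp\hat\psi$.

Let $A=\Op(a)$ and $B=\Op(b)$, where $a$ and $b$ have compact supports that meet $Z$ only inside $\mathcal O$, and $b=1$ near $\supp a$. Since $\norm{AB-A}\to0$,
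\[
L^{2-d}\tr(A\psi(\cP))=L^{2-d}\tr\big(B\psi(\cP)A\Pi_S\big)+L^{2-d}\tr\big((1-\Pi_S)B\psi(\cP)A\big)+o(1).
\]
The family $A\Pi_S$ is admissible and carried by $Z\cap\supp a$. By Lemma \ref{lem:propagate} and dominated convergence, the first term is at most
\[
\norm{\Pi_S}_2\int|\hat\psi(\tau)|\,\norm{BU(\tau)A\Pi_S}_2\,d\tau\to0 .
\]
The second is at most $C\norm{(1-\Pi_S)B\psi_1(\cP)}_2\leq C/S$, because $B\psi_1(\cP)$ is admissible. Hence $L^{2-d}\tr(A\psi(\cP))\to0$.

By Lemma \ref{lem:measure}, the sets $\mathcal O$ cover all the mass of the defect measure of $\psi_1(\cP)$. We can therefore choose a finite sum $A$ of such operators for which $\limsup\norm{(1-A)\psi_1(\cP)}_2$ is as small as we wish. Since $L^{2-d}|\tr((1-A)\psi(\cP))|\leq C\norm{(1-A)\psi_1(\cP)}_2$, the claim follows.

\emph{The case $E_\infty\leq-1$.} Let $P_0$ be the direct sum of the layer operators of half-spaces, one for each face, and let $\cP_0=L(P_0-E)$. Let $0\leq\chi(x)\leq1$ be smooth, with compact support in the open faces. We use $\chi$ to pass between the spaces on which $P$ and $P_0$ act. Then
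\[
\cP_0\chi-\chi\cP=\Op(-2i\xi\cdot\nabla\chi)+O(h).
\]
The weight in \eqref{eqn:interior} now concentrates at $\xi=0$, so $\norm{(\cP_0\chi-\chi\cP)\Pi_S}_2\to0$. For real $\psi\in C_c^\infty(\R)$, Duhamel's formula gives
\[
\norm{(\psi(\cP_0)\chi-\chi\psi(\cP))\Pi_S}_2\to0 .
\]
For large $S$ we have $\psi(\cP)\Pi_S=\psi(\cP)$, while
\[
\norm{\psi(\cP_0)\chi(1-\Pi_S)}_2\leq S^{-1}\norm{\cP\chi\psi(\cP_0)}_2\leq C_\chi/S .
\]
Therefore
\[
\lim\norm{\chi\psi(\cP)}_2^2=\lim\norm{\psi(\cP_0)\chi}_2^2=\frac{1}{|\pa\Omega|}\int_{\pa\Omega}\chi^2\cdot\int\psi^2\,d\nu^0 .
\]
Letting $\chi$ increase to $1$ and using \eqref{eqn:noedge}, we get $\int\psi^2d\nu=\int\psi^2d\nu^0$. Thus $\nu=\nu^0$.
\end{proof}

\section{Application to three-dimensional polyhedra}\label{sec:app}

In this section we evaluate the edge term for $d=3$.

\begin{proof}[Proof of Corollary \ref{cor:3d}]
Part 2 is Theorem \ref{thm:main} with $\sigma=\lambda/\gamma$, where only the first line of \eqref{eqn:Xi} contributes. For Part 1, dominated convergence shows that the edge $\ell$ contributes $\sigma|\ell|\,\pi^{-1}H(\alpha_\ell)+o(\sigma)$, where
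\[
H(\alpha)=\int_0^\infty\Xi_\alpha(\lambda)\,\lambda^{-2}\,d\lambda=\int_0^\infty\lambda^{-1}\,d\Xi_\alpha(\lambda).
\]
We must show that $H(\alpha)=\pi c(2\alpha)$. Both sides are continuous in $\alpha$, so we may assume that $\mu$ is not an odd integer.

Let $\varphi=\vartheta_+-\vartheta_-$. Then $\vartheta_-(0+)=0$, and $\varphi(0+)/\pi$ is the number of $m\geq1$ with $(2m-1)\alpha<\pi/2$. So $\Xi_\alpha$ jumps by $-\frac12$ at $\lambda=1$, and
\[
H(\alpha)=\sum_{(2m-1)\alpha<\pi/2}\frac1{\sin((2m-1)\alpha)}+\frac1\pi\int_0^\infty\frac{\varphi'(t)}{\cosh t}\,dt+\frac2\pi\int_0^\infty\frac{\vartheta_-'(t)}{\cosh t}\,dt-\frac12 .
\]
Since $\varphi'(t)=\Re\big(\mu\tan(\mu(\frac\pi2-it))\big)$, the second term is $(2\pi i)^{-1}\int\mu\tan(\mu z)\,dz/\sin z$, taken upwards along $\Re z=\pi/2$. Move this line to $\Re z=0$. The residues at $z=(2m-1)\alpha$ cancel the first term, and so the first two terms add up to
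\[
\frac1\pi\int_0^\infty\frac{\mu\tanh(\mu y)}{\sinh y}\,dy=\int_0^\infty\frac{\tanh(\pi\tau)}{\sinh(2\alpha\tau)}\,d\tau .
\]

Set $q(\tau)=\tanh(\pi\tau)\coth(2\alpha\tau)-1$. By \eqref{eqn:minus}, $\vartheta_-'(t)=-\int_0^\infty q(\tau/2)\cos(2t\tau)\,d\tau$. Using $\int_0^\infty\cos(2t\tau)\,dt/\cosh t=\pi/(2\cosh(\pi\tau))$, the last two terms add up to
\[
-\int_0^\infty\frac{\tanh(\frac{\pi\tau}2)\coth(\alpha\tau)}{\cosh(\pi\tau)}\,d\tau=-\int_0^\infty\Big(\tanh(\pi\tau)-\tanh\frac{\pi\tau}2\Big)\coth(\alpha\tau)\,d\tau .
\]
Finally, $\coth x-1/\sinh(2x)=\coth(2x)$, and therefore
\[
H(\alpha)=\int_0^\infty\big(q(\tau/2)-q(\tau)\big)\,d\tau=\int_0^\infty q(\tau)\,d\tau=\pi c(2\alpha).
\]
The formula for $\sigma_j$ follows by inverting the asymptotics of $N_\gamma$.
\end{proof}

\end{document}
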